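# Gap-free streaming k-PCA at the matrix Bernstein rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Oja's algorithm, started at random and using $O(dk)$ memory, recovers the top $k$ eigenvectors of the mean of a matrix stream at the offline matrix Bernstein rate. No eigengap is needed, and the updates may have any rank. In spectral norm, the sample size depends only polylogarithmically on $k$, $d$ and the inverse failure probability. Its leading term is optimal up to a universal constant, even among algorithms with unlimited memory. In Frobenius norm, a second-moment bound suffices. This settles the case $k>1$ left open by Gu, Kumar, Tian and Yang.

## 1. The problem and prior work

Let $\Sigma\succeq0$ be a $d\times d$ matrix with eigenvalues $\lambda_1\ge\dots\ge\lambda_d$. We observe real matrices $A_t=\Sigma+E_t$, not necessarily symmetric. The $E_t$ are martingale differences; independent centred matrices are the main example. Write $\mathbb E_{t-1}$ for expectation given the past, $\|\cdot\|$ for the spectral norm and $\|\cdot\|_F$ for the Frobenius norm.

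The parameters of the matrix Bernstein inequality are numbers $V,M$ such that, almost surely,
$$\|\mathbb E_{t-1}E_tE_t^\top\|\le V,\qquad \|\mathbb E_{t-1}E_t^\top E_t\|\le V,\qquad \|E_t\|\le M.$$
Their Frobenius analogues are numbers $V_k,M_k$ such that, almost surely, for all $Q\in\mathbb R^{d\times k}$ with $\|Q\|\le1$,
$$\mathbb E_{t-1}\|E_tQ\|_F^2\le V_k,\qquad \|E_tQ\|_F\le M_k.$$
One may always take $V_k=kV$ and $M_k=\sqrt k\,M$.

**Oja's algorithm** draws a standard Gaussian matrix $G\in\mathbb R^{d\times k}$, independent of the stream, and computes
$$Q_0=\mathrm{QR}(G),\qquad Q_t=\mathrm{QR}\big((I+\eta_tA_t)Q_{t-1}\big).$$
Here QR is Gram–Schmidt orthonormalisation.

Let $P_\gamma$ be the projector onto the eigenvectors of $\Sigma$ with eigenvalue at most $\lambda_k-\gamma$. Given $0<\rho\le\lambda_k$, the **gap-free $k$-PCA problem** is to achieve $\|P_\rho Q_n\|\le\varepsilon$, or $\|P_\rho Q_n\|_F\le\varepsilon$. If $\lambda_k-\lambda_{k+1}\ge\rho$, these are the usual $\sin\Theta$ errors.

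With $d^2$ memory one can average the stream and diagonalise. Matrix Bernstein [12] and the Davis–Kahan theorem then give spectral error $\varepsilon$, with probability $1-\delta$, from
$$O\Big(\Big(\frac{V}{\rho^2\varepsilon^2}+\frac{M}{\rho\varepsilon}\Big)\log\frac{2d}{\delta}\Big)\tag{1}$$
samples. The question is whether $O(dk)$ memory suffices for this rate. The best previous results are as follows, with $\tilde O$ hiding logarithms.

- **$k=1$, with a gap.** Jain, Jin, Kakade, Netrapalli and Sidford [5] matched (1) with constant probability. They asked for an extension to $k>1$.
- **Rank-one updates.** Suppose $A_t=x_tx_t^\top$ with $\|x_t\|\le1$, and put $\Lambda_j=\lambda_1+\dots+\lambda_j$. Allen-Zhu and Li [2] obtained Frobenius error $\varepsilon$ from $\tilde O(\Lambda_{k'}/(\rho\varepsilon)^2)$ samples with a modified algorithm, where $k'$ counts all eigenvalues above $\lambda_k-\rho$. They note that this does not match their lower bound $\Omega(k\lambda_k/(\rho\varepsilon)^2)$.
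- **General symmetric updates, with a gap.** Huang, Niles-Weed and Ward [6] obtained spectral error $\varepsilon$ from $\tilde O\big(M_k^2/(\rho\varepsilon)^2+kM_k^2/(\rho\delta)^2\big)$ samples. Düngler and Sanyal [3, Appendix E] give a Frobenius version under the same assumptions.
- **$k=1$, gap-free.** Gu, Kumar, Tian and Yang [4] proved the bound $\tilde O(V/(\rho\varepsilon)^2+\lambda_1/\rho)$, assuming only the variance bound. It holds with constant probability, which they boost by aggregating several runs. They write: "We leave open the analogous question for $k$-PCA for $k>1$."

The works [8, 11, 14] give finer, distribution-specific bounds for rank-one updates. They do not treat general updates.

## 2. Results

Fix $\varepsilon\in(0,1)$ and $\delta\in(0,1/2]$. We treat three cases together.

| Case | Bounds assumed | Norm $\Vert\cdot\Vert_\star$ | $\mathsf v$ | $\mathsf m$ |
|---|---|---|---|---|
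| (a) | $V$ and $M$ | spectral | $V\log(2k/\delta)$ | $M\log(2k/\delta)$ |
| (b) | $V_k$ and $M_k$ | Frobenius | $V_k\log(2/\delta)$ | $M_k\log(2/\delta)$ |
| (c) | $V_k$ only | Frobenius | $V_k/\delta$ | $0$ |

The step sizes are the same in all cases:
$$\eta_t=\frac{8}{\rho\,\max\{n/H,\ t-n/2\}},\qquad H=12\log\frac{2d}{\varepsilon\delta}.\tag{2}$$

**Theorem 1.** There is a universal constant $C_0$ with the following property. Put $\kappa=\varepsilon^{-1}+\log(2d/\delta)$. In each of the three cases, if
$$n\ \ge\ C_0\Big(\frac{\mathsf v\,\kappa^2}{\rho^2}+\frac{\mathsf m\,\kappa}{\rho}\Big)+\frac{8H\lambda_k}{\rho},\tag{3}$$
then $\|P_\rho Q_n\|_\star\le\varepsilon$ with probability at least $1-\delta$.

When $\varepsilon\le1/\log(2d/\delta)$, case (a) needs
$$O\Big(\Big(\frac{V}{\rho^2\varepsilon^2}+\frac{M}{\rho\varepsilon}\Big)\log\frac{2k}{\delta}+\frac{\lambda_k}{\rho}\log\frac{2d}{\varepsilon\delta}\Big)$$
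samples. This is (1) with $\log d$ improved to $\log k$, plus the iteration count of the noiseless power method.

Case (a) is new even when there is a gap. Compared with [6], it replaces $M_k^2$, which can be as large as $kM^2$, by $V\le M^2$. It also removes the factor $k/\delta^2$ from the initial phase.

Case (c) answers the question of [4] in their variance-only model. With constant success probability, $\tilde O(kV/(\rho\varepsilon)^2+\lambda_k/\rho)$ samples suffice.

**Theorem 2.** Let $d\ge2k$, $V,\rho>0$, $\delta\le1/16$ and $\varepsilon\le\frac18\min\{1,\sqrt V/\rho\}$. Consider the i.i.d. symmetric streams with parameters $V$ and $M=2\sqrt V$, and with $\lambda_k=\rho$ and $\lambda_{k+1}=0$. Suppose an estimator with $k$ orthonormal columns has error at most $\varepsilon$ with probability at least $1-\delta$ on every such stream. Then, whatever memory it uses,
$$n\ge\frac{V\log(2k/\delta)}{45\,\rho^2\varepsilon^2}\quad\text{(spectral error)},\qquad n\ge\frac{kV}{128\,\rho^2\varepsilon^2}\quad\text{(Frobenius error)}.$$

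So the $\varepsilon^{-2}$ term of Theorem 1 is optimal up to a universal constant in case (a), including its logarithm. The same holds in case (c) with $V_k=kV$ and $\delta=1/16$. We do not claim that the other terms of (3) are optimal, in particular the $\log^2 d$ term.

**Corollary 3.** Suppose $A_t=x_tx_t^\top$ are i.i.d. with $\|x_t\|\le1$.

1. Oja's algorithm achieves $\|P_\rho Q_n\|_F\le\varepsilon$ with probability $1-\delta$ from $\tilde O(\Lambda_k/(\rho\varepsilon)^2)$ samples.
2. For $0<\rho\le\lambda_1$, after $\tilde O(\lambda_1/\rho^2)$ samples, with probability $1-\delta$ the columns of $Q_n$ satisfy $q_j^\top\Sigma q_j\ge\lambda_j-2\rho$ for all $j\le k$.

Part 1 replaces $\Lambda_{k'}$ by $\Lambda_k$. It matches the gap-free lower bound of [2], up to logarithms, whenever $\lambda_1=O(\lambda_k)$. Part 2 improves the bound $\tilde O(k/(\rho\delta)^2)$ of [2, Theorem 3].

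### The idea

Put
$$B_n=(I+\eta_nA_n)\cdots(I+\eta_1A_1),\qquad \pi(\mu)=\prod_{t=1}^n(1+\eta_t\mu).$$
Then $Q_n$ is an orthonormal basis for the range of $B_nQ_0$.

We expand about the mean dynamics, as do Kumar, Pandey and Sarkar [7], who build on [9] to obtain entrywise confidence intervals for $k=1$. They replace the random normaliser of the iterate by a multiple of the deterministic number $\pi(\lambda_1)$. They then split the result into a noiseless term, a Hájek term linear in the noise, and a higher-order remainder. Bernstein's inequality applies to the Hájek term with its true variance.

For $k>1$ the normaliser is a matrix, and at a random start it is badly conditioned. Xu and Li [14] remark that the approach does not readily extend to this case.

We make a deterministic normaliser part of the stream. We replace $A_t$ by $A_t\oplus\mu I_k$. The $k$ added coordinates carry no noise and grow by exactly $\pi(\mu)$. By placing mass on them, *every* initialisation becomes a warm start, and there the three-term expansion works. A second use of the same device shows that the real coordinates eventually dominate the added ones. The added coordinates appear only in the proof.

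Below, $C$ denotes universal constants that may change from line to line.

## 3. Two lemmas

The first lemma is a matrix Bernstein inequality that allows predictable contractions between steps. Its proof combines the Golden–Thompson method of [1] with an intrinsic-dimension argument in the spirit of [10, 12].

**Lemma 4.** Let $\xi_1,\dots,\xi_n$ be $p\times k$ martingale differences, where $p\ge k$. Let $\Psi_0=0$ and
$$\Psi_t=S_t\Psi_{t-1}T_t+\xi_t,$$
where $S_t,T_t$ are predictable matrices of spectral norm at most $1$. Let $v_t$ be deterministic numbers and put $v=\sum_tv_t$. Each conclusion below holds with probability at least $1-\alpha$.

(a) If $\|\xi_t\|\le m$, $\|\mathbb E_{t-1}\xi_t\xi_t^\top\|\le v_t$ and $\|\mathbb E_{t-1}\xi_t^\top\xi_t\|\le v_t$, then
$$\max_t\|\Psi_t\|\le3\sqrt{v\log(2k/\alpha)}+m\log(2k/\alpha).$$

(b) If $\|\xi_t\|_F\le m$ and $\mathbb E_{t-1}\|\xi_t\|_F^2\le v_t$, then
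$$\max_t\|\Psi_t\|_F\le3\sqrt{v\log(2/\alpha)}+m\log(2/\alpha).$$

(c) If $\mathbb E_{t-1}\|\xi_t\|_F^2\le v_t$, then $\max_t\|\Psi_t\|_F\le\sqrt{v/\alpha}$.

*Proof.* We use Ville's inequality: a nonnegative supermartingale started at $a$ ever exceeds $a/\alpha$ with probability at most $\alpha$.

(a) We may assume $m,v>0$. Fix $0<\theta\le1/m$. For a $p\times k$ matrix $X$ with singular values $\sigma_i(X)$, set
$$\widetilde X=\begin{pmatrix}0&X\\X^\top&0\end{pmatrix},\qquad 
\Phi(X)=\operatorname{tr}e^{\theta\widetilde X}-(p-k)=2\sum_{i=1}^k\cosh(\theta\sigma_i(X)).$$
Take $X=S_t\Psi_{t-1}T_t$. Contractions do not increase singular values, so $\Phi(X)\le\Phi(\Psi_{t-1})$.

The matrix $\Gamma=\mathbb E_{t-1}\widetilde\xi_t^{\,2}$ satisfies $\|\Gamma\|\le v_t$ and $\operatorname{tr}\Gamma\le2kv_t$. The Golden–Thompson inequality $\operatorname{tr}e^{A+B}\le\operatorname{tr}(e^Ae^B)$, together with $e^x\le1+x+x^2$ for $|x|\le1$, gives
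$$\mathbb E_{t-1}\Phi(\Psi_t)\le\Phi(X)+\theta^2\operatorname{tr}\big(e^{\theta\widetilde X}\Gamma\big).$$
The trace norm of $e^{\theta\widetilde X}-I$ is $2\sum_i\sinh(\theta\sigma_i(X))\le\Phi(X)$. Also $2k\le\Phi(X)$. Hence
$$\operatorname{tr}\big(e^{\theta\widetilde X}\Gamma\big)\le\operatorname{tr}\Gamma+v_t\Phi(X)\le2v_t\Phi(X).$$

Thus $\Phi(\Psi_t)\exp(-2\theta^2\sum_{s\le t}v_s)$ is a supermartingale started at $2k$. Since $e^{\theta\|\Psi_t\|}\le\Phi(\Psi_t)$, with probability at least $1-\alpha$,
$$\max_t\|\Psi_t\|\le2\theta v+\theta^{-1}\log(2k/\alpha).$$
Choose $\theta=\min\{1/m,\sqrt{\log(2k/\alpha)/(2v)}\}$.

(b) Repeat the argument with each matrix written as a single column of length $pk$. The inequality $\Phi(X)\le\Phi(\Psi_{t-1})$ still holds, because contractions do not increase the Frobenius norm.

(c) The process $\|\Psi_t\|_F^2+\sum_{s>t}v_s$ is a nonnegative supermartingale started at $v$. ∎

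The second lemma separates one noisy step into a linear part and a quadratic remainder.

**Lemma 5.** Let $\Pi_+,\Pi_-$ be complementary orthogonal projectors. Let $U=\Pi_+U$ and $W=\Pi_-W$ be fixed matrices with $k$ columns, with $U^\top U=I$ and $\|W\|\le2$. Let $\Xi$ be a centred, square-integrable random matrix of the same size. Put $X=\Pi_+\Xi$ and $Y=\Pi_-\Xi$. If $\|\Xi\|\le1/5$, define
$$N=\big((U+X)^\top(U+X)\big)^{-1/2},\qquad \Delta=(W+Y)N-W.$$
Otherwise set $\Delta=0$.

1. We have $\|\Delta\|\le8\|\Xi\|$, $\|\Delta\|_F\le8\|\Xi\|_F$ and $\|\mathbb E\Delta\|_F\le22\,\mathbb E\|\Xi\|_F^2$.
2. Suppose $\|\Xi\|\le1/5$ almost surely, $\|\mathbb E\,\Xi\Xi^\top\|\le v$ and $\|\mathbb E\,\Xi^\top\Xi\|\le v$. Then $\|\mathbb E\Delta\Delta^\top\|$, $\|\mathbb E\Delta^\top\Delta\|$ and $\|\mathbb E\Delta\|$ are all at most $Cv$.

*Proof.* Suppose first that $\|\Xi\|\le1/5$. Then $N=(I+K)^{-1/2}$, where
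$$K=U^\top X+X^\top U+X^\top X.$$
We have $\|K\|\le1/2$, and $\|K\|_\star\le3\|\Xi\|_\star$ in both norms. For $|x|\le1/2$,
$$|(1+x)^{-1/2}-1|\le|x|,\qquad 0\le(1+x)^{-1/2}-1+x/2\le x^2.$$
So $J=N-I$ satisfies $J^2\preceq K^2$, and $J=-K/2+R$ with $0\preceq R\preceq K^2$. Now
$$\Delta=Y+(W+Y)J=WJ+YN.\tag{4}$$
The first form gives $\|\Delta\|_\star\le8\|\Xi\|_\star$. Expanding the second gives
$$\Delta=\mathcal L+W\big(R-\tfrac12X^\top X\big)+YJ,\qquad \mathcal L=Y-\tfrac12W(U^\top X+X^\top U).\tag{5}$$
Hence $\|\Delta-\mathcal L\|_F\le22\|\Xi\|_F^2$.

If instead $\|\Xi\|>1/5$, then $\|\Delta-\mathcal L\|_F=\|\mathcal L\|_F\le3\|\Xi\|_F\le15\|\Xi\|_F^2$. Since $\mathcal L$ is linear in $\Xi$, we have $\mathbb E\mathcal L=0$. This proves part 1.

For part 2, observe that
$$\mathbb EK^2\preceq3\,\mathbb E\big[X^\top UU^\top X+U^\top XX^\top U+(X^\top X)^2\big]\preceq7vI.$$
The two forms in (4), with $\|W+Y\|\le11/5$ and $\|N\|\le3/2$, give
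$$\Delta^\top\Delta\preceq2Y^\top Y+10K^2,\qquad \Delta\Delta^\top\preceq2WK^2W^\top+5YY^\top.$$
Taking expectations proves the two variance bounds.

Finally take expectations in (5). We have $\|\mathbb ER\|\le7v$ and $\|\mathbb EX^\top X\|\le v$. By Cauchy–Schwarz,
$$\|\mathbb E[YJ]\|\le\|\mathbb EYY^\top\|^{1/2}\|\mathbb EJ^2\|^{1/2}\le\sqrt7\,v.$$
So $\|\mathbb E\Delta\|\le Cv$. ∎

## 4. A warm start without a gap

Local recursions for Oja's algorithm appear in [2, 6, 14], where the iterate is normalised by its component along the top $k$ eigenvectors. We normalise by its component in an invariant subspace of arbitrary dimension, lying above a threshold $\mu$.

In this section the stream may have any dimension. It satisfies one of the cases (a)–(c), and the positive deterministic step sizes are arbitrary. Fix the following data.

- A number $\mu\ge0$ and complementary orthogonal projectors $\Pi_+,\Pi_-$ commuting with $\Sigma$. The eigenvalues of $\Sigma$ are at least $\mu$ on the range of $\Pi_+$ and at most $\mu$ on the range of $\Pi_-$.
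- An orthogonal projector $P\preceq\Pi_-$ commuting with $\Sigma$, and numbers $\beta_t\in(0,1]$ with $\|P(I+\eta_t\Sigma)\|\le\beta_t(1+\eta_t\mu)$.

The choice $P=\Pi_-$, $\beta_t=1$ is always admissible. Put
$$w_t=\prod_{s=t+1}^n\beta_s,\qquad 
\mathcal E(w)=\Big(\mathsf v\sum_{t=1}^n\eta_t^2w_t\Big)^{1/2}+\mathsf m\max_{1\le t\le n}\eta_tw_t.$$
Call a matrix $Z$ with $k$ columns *normalised* if $\Pi_+Z$ has orthonormal columns.

**Proposition 6.** There is a universal $c>0$ with the following property. Suppose
$$\mathsf v\sum_t\eta_t^2\le c,\qquad \mathsf m\max_t\eta_t\le c.\tag{6}$$
Let $Z_0$ be a fixed normalised matrix with $\|\Pi_-Z_0\|\le1$. With probability at least $1-\delta/4$, there is an invertible matrix $T$ such that $Z_n=B_nZ_0T$ is normalised and
$$\|\Pi_-Z_n\|\le2,\qquad \|PZ_n\|_\star\le\sqrt k\,w_0+C\,\mathcal E(w).$$

*Proof.* Assume $c\le1/12$. The constants $C$ below do not depend on $c$.

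*Construction.* We define normalised matrices $Z_t=U_t+W_t$, where $U_t=\Pi_+Z_t$ and $W_t=\Pi_-Z_t$. Set
$$D_t=\frac{I+\eta_t\Sigma}{1+\eta_t\mu},\qquad 
T_t=(U_{t-1}^\top D_t^2U_{t-1})^{-1/2},\qquad 
\Xi_t=\frac{\eta_t}{1+\eta_t\mu}E_tZ_{t-1}T_t.$$
We have $D_t\succeq I$ on the range of $\Pi_+$, so $\|T_t\|\le1$. We have $0\preceq D_t\preceq I$ on the range of $\Pi_-$. Therefore $U'=D_tU_{t-1}T_t$ has orthonormal columns, and $W'=D_tW_{t-1}T_t$ satisfies $\|W'\|\le\|W_{t-1}\|$. Moreover,
$$\frac{(I+\eta_tA_t)Z_{t-1}T_t}{1+\eta_t\mu}=U'+W'+\Xi_t.\tag{7}$$

Call step $t$ *regular* if $\|W_{t-1}\|\le2$ and $\|\Xi_t\|\le1/5$. At a regular step, put $Z_t=(U'+W'+\Xi_t)N$, with $N$ from Lemma 5 applied to $U',W',\Xi_t$. At any other step, put $Z_t=U'+W'$. In both cases $Z_t$ is normalised, and
$$W_t=D_tW_{t-1}T_t+\Delta_t.\tag{8}$$
Here $\Delta_t$ is the increment of Lemma 5 if $\|W_{t-1}\|\le2$, and $\Delta_t=0$ otherwise. If all steps are regular, (7) shows that $Z_n=B_nZ_0T$ with $T$ invertible.

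*The increments.* Suppose $\|W_{t-1}\|\le2$. Then $Z_{t-1}T_t$ is predictable and has norm at most $\sqrt5$. In cases (a) and (b), it follows that $\|\Xi_t\|\le\sqrt5\,\eta_t\mathsf m\le1/5$. Applying Lemma 5 conditionally on the past gives the following bounds, which are trivial when $\|W_{t-1}\|>2$.

- In case (a), $\|\Delta_t\|\le C\eta_tM$. The matrices $\mathbb E_{t-1}\Delta_t$, $\mathbb E_{t-1}\Delta_t\Delta_t^\top$ and $\mathbb E_{t-1}\Delta_t^\top\Delta_t$ have norm at most $C\eta_t^2V$.
- In cases (b) and (c), $\|\mathbb E_{t-1}\Delta_t\|_F$ and $\mathbb E_{t-1}\|\Delta_t\|_F^2$ are at most $C\eta_t^2V_k$. In case (b), also $\|\Delta_t\|_F\le C\eta_tM_k$.

*The three-term expansion.* The matrix $S_t=PD_t/\beta_t$ has norm at most $1$. Since $w_{t-1}=\beta_tw_t$, equation (8) gives
$$w_tPW_t=S_t\,(w_{t-1}PW_{t-1})\,T_t+w_tP\Delta_t.$$
By linearity, $w_tPW_t=\Psi^0_t+\Psi^1_t+\Psi^2_t$, where each term follows this recursion with its own input:

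- The noiseless term $\Psi^0_t$ starts at $w_0PW_0$ and has no input.
- The martingale term $\Psi^1_t$ starts at $0$ and has input $w_tP(\Delta_t-\mathbb E_{t-1}\Delta_t)$.
- The remainder $\Psi^2_t$ starts at $0$ and has input $w_tP\,\mathbb E_{t-1}\Delta_t$.

On every sample path,
$$\|\Psi^0_t\|\le w_0,\qquad \|\Psi^2_t\|_\star\le C\mathsf v\sum_s\eta_s^2w_s\le C\,\mathcal E(w).$$
The last inequality uses $\mathsf v\sum_s\eta_s^2w_s\le1$.

Centring does not increase the second moments and at most doubles the almost-sure bound. So the matching part of Lemma 4 applies to $\Psi^1_t$. Take $\alpha=\delta/12$ and use $w_t^2\le w_t$. With probability at least $1-\delta/12$,
$$\max_t\|\Psi^1_t+\Psi^2_t\|_\star\le C\,\mathcal E(w).\tag{9}$$
At $t=n$ we have $w_n=1$, so this gives the claimed bound on $\|PZ_n\|_\star$.

*Regularity.* Apply (9) once more, with $P=\Pi_-$ and $\beta_t=1$. With probability at least $1-\delta/12$, for all $t$,
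$$\|W_t\|\le1+C(\sqrt c+c)\le2,$$
provided $c$ is small. In cases (a) and (b), every step is then regular. In case (c), Markov's inequality gives
$$\mathbb P\big(\exists t:\ \|W_{t-1}\|\le2,\ \|\Xi_t\|>1/5\big)\le125\,V_k\sum_t\eta_t^2\le125\,c\,\delta\le\delta/12$$
for small $c$. The three failure probabilities sum to at most $\delta/4$. ∎

## 5. Proof of Theorem 1

We prove a stronger statement. Under (3), for each fixed $\gamma\in[\rho,\lambda_k]$, with probability at least $1-\delta$,
$$\|P_\gamma Q_n\|_\star\le\sqrt{2k}\,\frac\rho\gamma\,e^{-H/2}+C\Big(\sqrt{\frac{\mathsf v}{\rho\gamma n}}+\frac{\mathsf m}{\rho n}\Big).\tag{10}$$
Since $e^{-H/2}=(\varepsilon\delta/2d)^6$, the right side is at most $\varepsilon$ when $\gamma=\rho$ and $C_0$ is large.

**Step 1: the step sizes.** By (2) and (3), the $\eta_t$ are nonincreasing, and
$$\eta_1=\frac{8H}{\rho n}\le\frac1{\lambda_k},\qquad \eta_n=\frac{16}{\rho n},\qquad 
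\sum_t\eta_t\ge\frac{2H}\rho,\qquad \sum_t\eta_t^2\le\frac{64H^2}{\rho^2n}.$$
As $H\le12\kappa$, condition (6) holds when $C_0$ is large.

Put $\mu=\lambda_k-\rho/2$ and $\beta_t=1-\gamma\eta_t/4$. Using $\eta_t\lambda_k\le1$ and $\gamma\ge\rho$, we get
$$\frac{1+\eta_t(\lambda_k-\gamma)}{1+\eta_t\mu}\le\beta_t,\qquad 
\frac{\pi(\mu)}{\pi(\lambda_k)}\le\prod_t\Big(1-\frac{\rho\eta_t}4\Big)\le e^{-H/2}.\tag{11}$$

Set $\eta_0=\eta_1$. By (2), $1/\eta_t-1/\eta_{t-1}\le\rho/8$, so $\eta_t/\eta_{t-1}\ge1-\gamma\eta_t/8$. Also $\beta_t\le(1-\gamma\eta_t/8)^2$. Therefore
$$\eta_tw_t-\eta_{t-1}w_{t-1}=w_t(\eta_t-\beta_t\eta_{t-1})\ge\frac\gamma8\,\eta_t^2w_t.$$
So $\eta_tw_t$ is increasing, and the sum of the right sides is bounded by telescoping. We obtain
$$\max_t\eta_tw_t=\eta_n,\qquad \sum_t\eta_t^2w_t\le\frac{8\eta_n}\gamma,\qquad 
w_0\le e^{-H\gamma/(2\rho)}\le\frac\rho\gamma e^{-H/2}.\tag{12}$$

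**Step 2: $B_n$ has $k$ large singular values.** For any $\nu\ge0$, the stream $A_t\oplus\nu I_k$ on $\mathbb R^{d+k}$ has mean $\Sigma\oplus\nu I_k$ and noise $E_t\oplus0$. Its noise parameters are unchanged, and its Oja product is $B_n\oplus\pi(\nu)I_k$.

Take $\nu=\lambda_k$, and apply Proposition 6 with threshold $\lambda_k$. Let $F\in\mathbb R^{d\times k}$ contain orthonormal eigenvectors for $\lambda_1,\dots,\lambda_k$. Let $\Pi_+$ project onto their span, so the added coordinates belong to the range of $\Pi_-$.

The matrix $Z_0=\binom{F}{I_k}$ is normalised, and $\|\Pi_-Z_0\|=1$. With probability at least $1-\delta/4$, every vector $z$ in the range of $\binom{B_nF}{\pi(\lambda_k)I_k}$ therefore satisfies $\|\Pi_-z\|\le2\|\Pi_+z\|$. In particular, $\pi(\lambda_k)\|a\|\le2\|B_nFa\|$ for all $a\in\mathbb R^k$. Hence
$$\sigma_k(B_n)\ge\pi(\lambda_k)/2.\tag{13}$$

**Step 3: the random start grows in every direction.** As in [5], we view the algorithm as one power step with $B_n$. Let $O\in\mathbb R^{d\times k}$ contain top right singular vectors of $B_n$. Then
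$$\sigma_k(B_nQ_0)\ge\sigma_k(B_n)\,\sigma_k(O^\top Q_0)\ge\sigma_k(B_n)\,\frac{\sigma_k(O^\top G)}{\|G\|}.$$

Since $G$ is independent of the stream, $O^\top G$ is a standard Gaussian $k\times k$ matrix. Let $h_i$ be the distance from its $i$th column to the span of the others. Each $h_i$ is distributed as $|\mathcal N(0,1)|$, and $\|(O^\top G)^{-1}\|_F^2=\sum_ih_i^{-2}$.

With probability at least $1-\delta/8$, all $h_i\ge\delta/(8k)$, and so $\sigma_k(O^\top G)\ge\delta/(8k^{3/2})$. By Markov's inequality, $\|G\|^2\le8dk/\delta$ with probability at least $1-\delta/8$. On these events, $\sigma_k(O^\top G)/\|G\|\ge(\delta/2d)^5$.

Combining this with (13) and (11), with probability at least $1-\delta/2$,
$$\sigma_k(B_nQ_0)\ge(\delta/2d)^6\,\pi(\lambda_k)\ge\pi(\mu).\tag{14}$$
On this event no iterate loses rank, and $B_nQ_0=Q_nR$ with $\|R^{-1}\|\le1/\pi(\mu)$.

**Step 4: every start is warm in the enlarged stream.** Now use the stream $A_t\oplus\mu I_k$, with threshold $\mu=\lambda_k-\rho/2$. This time the added coordinates belong to the range of $\Pi_+$. Precisely, let $\Pi$ project onto the eigenvectors of $\Sigma$ with eigenvalue above $\mu$, and set
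$$\Pi_+=\Pi\oplus I_k,\qquad P=P_\gamma\oplus0,\qquad 
Z_0=\binom{Q_0}{I_k}(I+Q_0^\top\Pi Q_0)^{-1/2}.$$
For every value of $Q_0$, the matrix $Z_0$ is normalised and $\|\Pi_-Z_0\|\le1$. The numbers $\beta_t$ are admissible by (11).

Condition on $G$ only, which does not change the law of the stream, and apply Proposition 6. With probability at least $1-\delta/4$, there is an invertible $T'$ such that
$$Z_n=\binom{B_nQ_0}{\pi(\mu)I_k}T'$$
is normalised and $\|PZ_n\|_\star\le\sqrt k\,w_0+C\,\mathcal E(w)$.

**Step 5: removing the added coordinates.** By a union bound, the events of Steps 3 and 4 both hold with probability at least $1-\delta$. On their intersection, put $L=(RT')^{-1}$. Then
$$Z_nL=\binom{Q_n}{\pi(\mu)R^{-1}},$$
which has norm at most $\sqrt2$ by (14). Since $\Pi_+Z_n$ has orthonormal columns, $\|L\|=\|\Pi_+Z_nL\|\le\sqrt2$. Therefore
$$\|P_\gamma Q_n\|_\star=\|PZ_nL\|_\star\le\sqrt{2k}\,w_0+C\,\mathcal E(w).$$
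Substituting (12) and $\eta_n=16/(\rho n)$ gives (10). ∎

## 6. Proof of Corollary 3

Here $\mathbb EE_t^2=\mathbb E[\|x_t\|^2x_tx_t^\top]-\Sigma^2\preceq\Sigma$. So we may take $V=\lambda_1$, $M=1$, $V_k=\Lambda_k$ and $M_k=2$.

Part 1 is Theorem 1(b). The other terms of (3) are absorbed because $\rho\le\lambda_k\le\Lambda_k\le1$.

For part 2 we sum over spectral scales, as [4] does for $k=1$. Let $r=1+\lfloor\log_2(\lambda_1/\rho)\rfloor$. Use (2) with $\varepsilon=1/2$ and with $\delta/(kr)$ in place of $\delta$. Let $\mathsf v,\mathsf m$ be the corresponding values in case (a).

The first $j$ columns of $Q_n$ form a run of the algorithm with $k=j$. Condition (3) holds for all these runs once $n\ge\tilde O(\lambda_1/\rho^2)$. Indices with $\lambda_j<\rho$ need no proof. For the others, let $P^{(j)}_\gamma$ project onto the eigenvalues at most $\lambda_j-\gamma$. By a union bound, with probability at least $1-\delta$, inequality (10) holds for all such $j\le k$ and all scales $\gamma_i=2^i\rho\le\lambda_j$, $i\ge0$.

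Every real $s\le\lambda_j$ satisfies $s\le\rho+\sum_i\gamma_i\mathbf 1\{s\ge\gamma_i\}$. Applying this to the eigenvalues of $\lambda_jI-\Sigma$ gives
$$\lambda_j-q_j^\top\Sigma q_j\le\rho+\sum_i\gamma_i\|P^{(j)}_{\gamma_i}q_j\|^2
\le\rho+12k\rho\,e^{-H}+C\Big(\frac{r\,\mathsf v}{\rho n}+\frac{\lambda_1\mathsf m^2}{\rho^2n^2}\Big).$$
We have $12ke^{-H}\le1/2$, $\mathsf v=\tilde O(\lambda_1)$, $\mathsf m=\tilde O(1)$ and $\rho\le\lambda_1$. So the right side is at most $2\rho$ for a suitable $n=\tilde O(\lambda_1/\rho^2)$. ∎

## 7. Proof of Theorem 2

We use a hypercube of instances, as in Assouad's method [13].

Fix $0<s\le\min\{1,\sqrt V/\rho\}$, and choose $\varphi$ with $\sin2\varphi=s$. For $\omega\in\{\pm1\}^k$, let $\Pi_\omega$ be block diagonal with $k$ blocks of size $2\times2$, padded with zeros. Block $i$ is the projector onto $(\cos\varphi,\ \omega_i\sin\varphi)$, so its off-diagonal entries equal $\omega_is/2$. Put $\Sigma=\rho\Pi_\omega$. Then $P_\rho=I-\Pi_\omega$.

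To form $A_t$, replace both off-diagonal entries in block $i$ of $\Sigma$ by $\sqrt V\,\zeta_{t,i}$. The $\zeta_{t,i}$ are independent random signs with mean $\omega_ia$, where $a=\rho s/(2\sqrt V)\le1/2$. Then $\mathbb EA_t=\Sigma$, $\mathbb EE_t^2\preceq VI$ and $\|E_t\|\le2\sqrt V$.

Draw $\omega$ uniformly. Let $p$ be the least possible error probability for guessing one sign $\omega_i$. The Kullback–Leibler divergence between the two laws of $\zeta_{t,i}$ is
$$a\log\frac{1+a}{1-a}\le4a^2=\frac{\rho^2s^2}V.$$
By the Bretagnolle–Huber inequality [13], the two error probabilities of any test between laws at divergence $D$ sum to at least $\frac12e^{-D}$. Hence
$$p\ge\tfrac14\exp(-n\rho^2s^2/V).\tag{15}$$

Given an estimator $\hat Q$, guess $\omega_i$ by the sign of the off-diagonal entry in block $i$ of $\hat Q\hat Q^\top$. Let $b$ be the number of wrong guesses. The blocks are independent, so the posterior of $\omega$ is a product measure. This gives
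$$\mathbb P(b=0)\le(1-p)^k,\qquad \mathbb Eb\ge kp.$$

For projectors of equal rank,
$$\|P_\rho\hat Q\|=\|\hat Q\hat Q^\top-\Pi_\omega\|,\qquad 2\|P_\rho\hat Q\|_F^2=\|\hat Q\hat Q^\top-\Pi_\omega\|_F^2.$$
Each wrong guess produces two entries of $\hat Q\hat Q^\top-\Pi_\omega$ of size at least $s/2$. So $\|P_\rho\hat Q\|\ge s/2$ when $b\ge1$, and $\|P_\rho\hat Q\|_F^2\ge bs^2/4$.

*Spectral error.* Take $s=3\varepsilon$. Success forces $b=0$, so $1-\delta\le e^{-kp}$ and hence $kp\le2\delta$. By (15) and $\delta\le1/16$,
$$\frac{9n\rho^2\varepsilon^2}V\ge\log\frac k{8\delta}\ge\frac15\log\frac{2k}\delta.$$

*Frobenius error.* Take $s=8\varepsilon/\sqrt k$, and suppose $n\le kV/(128\rho^2\varepsilon^2)$. Then (15) gives $p\ge\frac14e^{-1/2}>1/7$. Since $b\le k$, it follows that $\mathbb P(b\ge k/14)\ge1/14>\delta$. On that event $\|P_\rho\hat Q\|_F^2\ge ks^2/56>\varepsilon^2$, which contradicts the assumed guarantee. ∎
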